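\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pr}[thm]{Proposition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\hn}{\mathbb{H}^n}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tanm}{Tan}

\begin{document}
\title{Riesz transforms and rectifiability in the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}

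\begin{abstract}
We show that a measure in a Heisenberg group with positive and finite lower and upper $s$-densities, and with finite maximal $s$-Riesz transform, is rectifiable: at almost every point all its tangent measures are Haar measures of one homogeneous subgroup. For Ahlfors-David regular measures of any dimension we characterize the $L^2$-boundedness of the transform by a Carleson condition on the distance to such Haar measures. An example shows that the lower density assumption cannot be omitted.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the structure that the boundedness of one singular integral imposes on a measure in the Heisenberg group $\hn$. We start with the Euclidean background. The question is usually posed for the following measures.

\begin{df}
A Borel measure $\mu$ on a metric space is $s$-AD-regular, with constant $C_0$, if
$$C_0^{-1}r^s\le\mu(B(x,r))\le C_0r^s\quad\text{whenever }x\in\spt\mu,\ 0<r<\diam\spt\mu.$$
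\end{df}

Suppose that $\mu$ is such a measure in $\R^n$ and that the kernel $|x|^{-s-1}x$ defines a bounded operator in $L^2(\mu)$. Then $s$ is an integer by Vihtil\"a \cite{V}. David and Semmes asked whether $\mu$ must be uniformly rectifiable, see \cite{DS}. This was proved for $s=1$ in \cite{MMV} and for $s=n-1$ in \cite{NTV1}, and a recent preprint of OpenAI \cite{OA} treats the remaining dimensions. By Tolsa \cite{To}, uniform rectifiability is equivalent to a Carleson condition on the $\alpha$-numbers, which measure the distance from $\mu$ to flat measures.

Chousionis and Mattila \cite{CM} introduced $s$-Riesz kernels $R_s$ in $\hn$. They considered measures with positive and finite lower and upper $s$-densities whose maximal transform is finite almost everywhere. They proved that $s$ is then an integer and that, at almost every point, \emph{some} tangent measure is a Haar measure of a homogeneous subgroup. They left open whether this approximation takes place at all small scales, and recalled that in $\R^n$ one expects even a quantitative equivalence.

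We settle both points in $\hn$, for all $n$ and $s$. Our main result, Theorem \ref{mthm}, says that under the assumptions of \cite{CM} \emph{every} tangent measure at a typical point is a Haar measure, and that the subgroup is unique. Thus $\mu$ is rectifiable in the sense of tangent measures, as in \cite{MSS} and \cite{AM}. Theorem \ref{qthm} says that, for AD-regular measures, the $L^2$-boundedness of $R_s$ is equivalent to a Carleson condition on $\alpha$-numbers, and also to the boundedness of all smooth odd homogeneous kernels.

Earlier results in this direction concern other operators. For $1$-regular sets in $\mathbb H^1$, a nonnegative kernel characterizes the subsets of regular curves, by \cite{CL}, \cite{FO} and \cite{CLZ}. Orponen \cite{Or} and Hoffman and Jaye \cite{HJ} draw geometric conclusions from the boundedness of all kernels in a large class. In parabolic space, \cite{HHM} obtains uniform rectifiability from one Riesz transform together with a flatness hypothesis. Note that $R_s$ is not the horizontal gradient of the fundamental solution of the sub-Laplacian, about which we claim nothing.

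Since $\R^n$ with its Riesz kernels is a horizontal subgroup of $\hn$, our problem contains the Euclidean one. We use no statement from \cite{OA}, but Lemma \ref{decay} follows its scheme: normalize the heights, bound their fractional energy, and apply a Liouville theorem. Reflectionless measures and Bessel inequalities for test functions come from \cite{JN1} and \cite{NTV1}, and touching balls from \cite{V} and \cite{CM}. Lemma \ref{pieces} is a variant of an argument in \cite{To}, and the comparison with neighbouring scales in Lemma \ref{alpha} is in the spirit of \cite{JNT}. Three difficulties are particular to $\hn$. The Liouville theorem is needed on non-abelian subgroups. Closeness to a horizontal subgroup does not pass to smaller scales, since a slightly tilted horizontal line has vertical tangents. Finally, there is no David-Semmes theory that turns flatness at most scales into a square function estimate or into uniqueness of tangents, so both have to be proved directly.

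In the last section we construct Cantor sets showing that Theorem \ref{mthm} fails without the lower density assumption. Even the integrality of $s$ fails, in contrast to the planar result of \cite{ENV}.

\section{Notation and Setting}

We write the points of $\hn=\R^{2n}\times\R$ as $p=(p',t_p)$. The group law is
$$p\cdot q=(p'+q',\,t_p+t_q+A(p',q')),\qquad A(z,w)=-2\sum_{i=1}^n(z_iw_{i+n}-z_{i+n}w_i),$$
so that $p^{-1}=-p$. We set $\delta_rp=(rp',r^2t_p)$, $\|p\|=(|p'|^4+t_p^2)^{1/4}$ and $d(p,q)=\|p^{-1}q\|$. Balls $B(p,r)$ and $B(r)=B(0,r)$, and Lipschitz functions, refer to $d$. The Euclidean distance is $d_E$, and E-Lipschitz refers to $d_E$. We fix a smooth nonincreasing function $\phi$ of $\|p\|$ which equals $1$ on $B(1/2)$ and is supported in $B(1)$.

A homogeneous subgroup is either vertical, $V_L=L\times\R$ for a linear subspace $L\subset\R^{2n}$, or horizontal, $L\times\{0\}$ with $A|_L=0$. The Hausdorff dimensions are $\dim L+2$ and $\dim L$. In both cases we write $V'=L$. Let $Gr(n,s)$ be the set of homogeneous subgroups of Hausdorff dimension $s$. Their Haar measures form the set $\mathcal H(n,s)$ and are called \emph{flat}. They are multiples of Lebesgue measure on $V$, invariant under inversion and under left and right translations of $V$.

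\begin{df}
An \emph{odd kernel} is a smooth function $K$ on $\hn\setminus\{0\}$ with $K(p^{-1})=-K(p)$ and $K(\delta_rp)=r^{-s}K(p)$. The $s$-Riesz kernel is the vector-valued odd kernel
$$R_s(p)=\left(\frac{p'}{\|p\|^{s+1}},\frac{t_p}{\|p\|^{s+2}}\right).$$
We say that $K$ is bounded in $L^2(\mu)$ if the operators $f\mapsto\int_{d(\cdot,y)>\e}K((\cdot)^{-1}y)f(y)\,d\mu y$ are bounded there uniformly in $\e>0$.
\end{df}

By the $T1$ theorem in spaces of homogeneous type, see \cite{DJS} or \cite{DH}, odd kernels are bounded for flat measures.

For a measure $\nu$ let $\nu_{x,r}(S)=r^{-s}\nu(x\cdot\delta_rS)$. Then $\sigma_{0,r}=\sigma$ if $\sigma$ is flat. The set $\tanm(\mu,a)$ consists of the nonzero Radon measures which are weak limits of $c_i\mu_{a,r_i}$ with $c_i>0$, $r_i\to0$.

\begin{df}
For a signed measure $\lambda$ let $[\lambda]$ be the supremum of $|\int\f\,d\lambda|$ over functions $\f$ supported in $B(1)$ with E-Lipschitz constant at most $1$. Put
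$$\alpha(\nu)=\inf_{\sigma\in\mathcal H(n,s)}[\nu-\sigma],\qquad\alpha_\mu(x,r)=\alpha(\mu_{x,r}).$$
\end{df}

Let $s\in\{1,\dots,2n+1\}$ and fix $C_0$. Let $\M$ be the set of $s$-AD-regular measures with constant $C_0$ whose support is unbounded and contains $0$. It is compact and metrizable in the weak topology, and weak convergence in $\M$ implies local Hausdorff convergence of the supports. Let $\F=\M\cap\mathcal H(n,s)$. The function $\alpha$ is continuous on $\M$. Testing with $\phi$ shows that the density of a flat measure near $\nu\in\M$ can be corrected so that it belongs to $\F$. So there is $\sigma\in\F$ with $[\nu-\sigma]\le C\alpha(\nu)$, and we call it an \emph{approximant} of $\nu$. Implicit constants may depend on $n$, on $C_0$, on the kernel, and on the radius $R$ when one is present.

Let $\mu\in\M$. For a bounded function $g$ on $\spt\mu\times(0,\infty)$ set
\begin{gather*}
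\|g\|_{\mathcal C}^2=\sup_{a\in\spt\mu,\ r_0>0}r_0^{-s}\int_{B(a,r_0)}\int_0^{r_0}g(x,r)^2\frac{dr}r\,d\mu x,\\
g^*(x,r)^2=\int_0^\infty\min\Big(\frac tr,\frac rt\Big)^{1/2}\Big(g(x,t)^2+\int\frac{r\,g(y,t)^2}{(r+d(x,y))^{s+1}}\,d\mu y\Big)\frac{dt}t.
\end{gather*}
We call $g$ \emph{Carleson} if $\|g\|_{\mathcal C}<\infty$, and a set Carleson if its indicator is. Fubini's theorem gives
\begin{equation}\label{star}
\|g^*\|_{\mathcal C}\lesssim\|g\|_{\mathcal C}+\|g\|_\infty.
\end{equation}
A function $g$ on $\M$ is identified with $g(x,r)=g(\mu_{x,r})$. In particular $\alpha^*(x,r)$ is a function of $\mu_{x,r}$, denoted by $\alpha^*(\mu_{x,r})$.

\begin{lm}\label{chain}
Let $\sigma$ be an approximant of $\nu\in\M$, and let $R\ge1$. Then
\begin{align}
[\nu_{0,\rho}-\sigma]&\lesssim\max(\rho,1/\rho)^{1/4}\alpha^*(\nu)&&\text{for }\rho>0,\label{c1}\\
\int_{B(R)}[\nu_{y,\rho}-\sigma]\,d\nu y&\lesssim\rho^{-1/4}\alpha^*(\nu)&&\text{for }0<\rho\le1.\label{c2}
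\end{align}
\end{lm}

\begin{proof}
Let $\sigma^{y,t}$ be an approximant of $\nu_{y,t}$. If $t\le t'\le4t$, then $[\nu_{y,t}-\sigma^{y,t'}]\lesssim\alpha_\nu(y,t')$, and hence
\begin{equation}\label{step}
\alpha_\nu(y,t)+[\sigma^{y,t}-\sigma^{y,t'}]\lesssim\alpha_\nu(y,t').
\end{equation}
Summing over dyadic scales, we get for $t_1\le t_2$
$$\alpha_\nu(y,t_1)+\alpha_\nu(y,t_2)+[\sigma^{y,t_1}-\sigma^{y,t_2}]\lesssim\int_{t_1}^{2t_2}\alpha_\nu(y,t)\frac{dt}t.$$
With the Cauchy-Schwarz inequality this gives \eqref{c1}. It also reduces \eqref{c2} to the bound $[\sigma^{y,1}-\sigma']\lesssim\e$, where $y\in B(R)$, $\sigma'=\sigma^{0,2R}$ and $\e=\alpha_\nu(y,1)+\alpha_\nu(0,2R)$.

Clearly $[\sigma^{y,1}-\sigma'_{y,1}]\lesssim\e$, and $\sigma'_{y,1}$ is the translate of $\sigma'$ to the affine subspace $y^{-1}V$, $V=\spt\sigma'$. The function $f=d_E(\cdot,y^{-1}V)$ is convex and $\sigma^{y,1}$ is symmetric, so $f(0)\lesssim\int f\phi\,d\sigma^{y,1}\lesssim\e$. Thus $y^{-1}V=wV$ with $|w|\lesssim\e$, and $[\sigma'_{y,1}-\sigma']\lesssim\e$.
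\end{proof}

For $\nu\in\M$, a \emph{test function} is a compactly supported Lipschitz function $\psi$ with $\int\psi\,d\nu=0$. Put
$$\E_\nu(\psi)=\iint\frac{|\psi(x)-\psi(y)|^2}{d(x,y)^{s+1}}\,d\nu x\,d\nu y.$$
For $\mu\in\M$ and $j\in\mathbb Z$, let $\D_j$ be a maximal $2^{-j}$-separated subset of $\spt\mu$. Points of different $\D_j$ are treated as different indices.

\begin{lm}\label{bessel}
For each $j$ and $q\in\D_j$, let $\psi_q$ be a test function for $\mu$, supported in $B_q=B(q,R2^{-j})$, with $\E_\mu(\psi_q)\le2^j$. Then $\|\sum c_q\psi_q\|_{L^2(\mu)}^2\lesssim\sum c_q^2$. Equivalently, $\sum|\int f\psi_q\,d\mu|^2\lesssim\|f\|^2_{L^2(\mu)}$.
\end{lm}

\begin{proof}
For $q\in\D_i$ and any $u$ with mean $m_qu$ on $B_q$,
$$\int_{B_q}|u-m_qu|^2\,d\mu\lesssim2^{-i}\int_{B_q}\int_{B_q}\frac{|u(x)-u(y)|^2}{d(x,y)^{s+1}}\,d\mu\,d\mu.$$
In particular $\|\psi_q\|_2\lesssim1$. Let $u_j=\sum_{\D_j}c_q\psi_q$ and $C_j=\sum_{\D_j}c_q^2$. By bounded overlap $\E_\mu(u_j)\lesssim2^jC_j$. For $i\ge j$, since the $\psi_q$ have mean zero,
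$$\Big|\int u_iu_j\,d\mu\Big|\lesssim\sum_{q\in\D_i}|c_q|\,\|u_j-m_qu_j\|_{L^2(B_q)}\lesssim2^{(j-i)/2}(C_iC_j)^{1/2}.$$
Summing over $i$ and $j$ proves the lemma.
\end{proof}

\section{Tangent measures and $s$-Riesz transforms}

\begin{thm}\label{mthm}
Let $s\in(0,2n+2)$ and let $\mu$ be a Radon measure in $\hn$ such that, for $\mu$ a.e.\ $p$,
\begin{equation}\label{dens}
0<\liminf_{r\to0}\frac{\mu(B(p,r))}{r^s}\le\limsup_{r\to0}\frac{\mu(B(p,r))}{r^s}<\infty
\end{equation}
and
\begin{equation}\label{maxbound}
\sup_{0<\e<1}\Big|\int_{B(p,1)\setminus B(p,\e)}R_s(p^{-1}q)\,d\mu q\Big|<\infty.
\end{equation}
Then $s$ is an integer, and for $\mu$ a.e.\ $a$ there is $V_a\in Gr(n,s)$ such that
$$\tanm(\mu,a)=\{c\,\mathcal H^s\lfloor V_a:0<c<\infty\}.$$
\end{thm}

That $s$ is an integer is part of \cite[Theorem 3.1]{CM}, and we assume it from now on. We shall deduce the rest from the following theorem, which is proved in Sections \ref{srefl} and \ref{sflat}.

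\begin{thm}\label{qthm}
Let $s\in\{1,\dots,2n+1\}$ and let $\mu$ be $s$-AD-regular in $\hn$. The following are equivalent.
\begin{enumerate}
\item[(i)] $R_s$ is bounded in $L^2(\mu)$.
\item[(ii)] There is $C$ such that, for $a\in\spt\mu$ and $0<r_0<\diam\spt\mu$,
$$\int_{B(a,r_0)}\int_0^{r_0}\alpha_\mu(x,r)^2\frac{dr}r\,d\mu x\le Cr_0^s.$$
\item[(iii)] Every odd kernel is bounded in $L^2(\mu)$.
\end{enumerate}
The constants control each other in terms of $n$, $C_0$ and the kernel.
\end{thm}

\begin{rem}
By Chebyshev's inequality and AD-regularity, (ii) implies the bilateral weak geometric lemma: outside a Carleson set of pairs $(x,r)$, the support is bilaterally $\e r$-close in $B(x,r)$ to some $xV$ with $V\in Gr(n,s)$. For $n=1$ and $s=3$, (ii) also implies the strong geometric lemma with exponent $2$. That estimate is not uniform over intrinsic Lipschitz graphs with a given constant, by \cite{CLY}. So (ii) cannot be replaced by a condition which all such graphs satisfy uniformly.
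\end{rem}

\begin{rem}\label{unb}
It suffices to consider $\mu\in\M$. Indeed, suppose that $E=\spt\mu$ contains $0$ and has diameter $1$. Add to $\mu$ the translate $\sigma$ of a flat measure to a coset at distance $3$ from $0$. The sum is AD-regular with unbounded support. Conditions (i) and (iii) are unaffected, because the cross terms are Hilbert-Schmidt operators. So is (ii), because $\alpha_{\mu+\sigma}(x,r)\lesssim1/r$ for $x\in E$, $r\ge1$, and $\alpha_{\mu+\sigma}(x,r)\lesssim r^{-s}1_{\{r\ge\dist(x,E)\}}$ for $x\in\spt\sigma$.
\end{rem}

\begin{pr}\label{unique}
If $\mu$ is $s$-AD-regular and satisfies (ii), then the conclusion of Theorem \ref{mthm} holds.
\end{pr}

\begin{proof}
We may assume $\mu\in\M$. Let $\Phi(p)=\Phi_1(|p'|)\Phi_2(t_p)\ge0$ be smooth. We take $\Phi_1=1$ on $[0,10]$ with support in $[0,20]$, and $\Phi_2=1$ on $[-32^2,32^2]$ with support in the doubled interval. Consider the barycentres
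$$b_j(x)=\frac{\int y'\,\Phi(\delta_{2^j}(x^{-1}y))\,d\mu y}{\int\Phi(\delta_{2^j}(x^{-1}y))\,d\mu y},\qquad\dist(x,\spt\mu)\le6\cdot2^{-j}.$$
If $\mu$ is replaced by a translate of a flat measure to $wV$, then $b_j(x)$ is the orthogonal projection of $x'$ onto $w'+V'$, and so does not depend on $j$. For vertical $V$ this follows by integrating in $t_y$ first. For horizontal $V$, the factor $\Phi_2$ equals $1$ wherever $\Phi_1\ne0$.

Let $X_e$, $e\in\R^{2n}$, be the left invariant horizontal vector fields, and let $Xb$ be the matrix $e\mapsto X_eb$. Put $N_j=Xb_j\,(Xb_j)^T$. We claim that $N_j(x)$ converges for $\mu$ a.e.\ $x$.

For $q\in\D_j$, $j\ge0$, let $\e_q$ be the minimum of $\alpha_\mu(x,100\cdot2^{-j})$ over $x\in\spt\mu\cap B(q,2^{-j})$. Let $\sigma_q$ be a corresponding approximant, translated to the minimizing point. Denote its subgroup by $V_q$, and the orthogonal projection onto $V_q'$ by $P_q$. We work in a fixed ball and consider only those $q$ which lie in a bounded neighbourhood of it. Put $B_q=B(q,2^{1-j})$ and $\e_j=\sum_{q\in\D_j}\e_q1_{B_q}$. By (ii) and \eqref{step},
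\begin{equation}\label{esum}
\sum_j\|\e_j\|^2_{L^2(\mu)}\approx\sum_j\sum_{q\in\D_j}\e_q^22^{-js}<\infty.
\end{equation}
After rescaling $B_q$ to unit size, the numerators and denominators of $b_j$ and $b_{j+1}$ change by $O(\e_q)$ in $C^3(B_q)$ when $\mu$ is replaced by $\sigma_q$. Hence $Xb_j=P_q+O(\e_q)$ on $B_q$, and $f_j=b_{j+1}-b_j$ is $O(\e_q)$ in the rescaled $C^3$ norm.

Let $(\chi_q)_{q\in\D_j}$ be a standard smooth partition of unity near $\spt\mu$, subordinate to the balls $B_q$. On $\spt\mu$ we get
$$N_{j+1}-N_j=\sum_{q\in\D_j}a_q+O(\e_j^2),\qquad a_q=X(\chi_qf_j)P_q+\big(X(\chi_qf_j)P_q\big)^T.$$
The entries of $a_q$ are derivatives along fields $X_e$ with $e\in V_q'$, so $\int a_q\,d\sigma_q=0$. Therefore $|\int a_q\,d\mu|\lesssim\e_q^22^{-js}$. Moving a multiple of $\chi_q$ into the error term, we may assume that $a_q$ is a test function, with Lipschitz constant $O(2^j\e_q)$. The errors are summable a.e.\ by \eqref{esum}.

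Let $g_j=\sum_{\D_j}a_q$. By Lemma \ref{bessel} and \eqref{esum}, $g=\sum g_j$ converges in $L^2(\mu)$. Let $\psi_{x,J}$ be the multiple of $\phi(\delta_{2^J}(x^{-1}\cdot))$ with integral $1$. Use the Lipschitz bound of $a_q$ for $j\le J$ and its cancellation for $j>J$. This gives
$$\Big|\sum_{j\le J}g_j(x)-\int g\,\psi_{x,J}\,d\mu\Big|\lesssim\sum_j2^{-|j-J|}\,\mathsf M\e_j(x),$$
where $\mathsf M$ is the Hardy-Littlewood maximal operator of $\mu$. By \eqref{esum} the right side tends to $0$ a.e.\ as $J\to\infty$. The Lebesgue differentiation theorem now proves the claim.

By (ii) and \eqref{step}, we also have $\alpha_\mu(x,r)\to0$ as $r\to0$ for a.e.\ $x$. At such a point, any limit $\lambda$ of a subsequence of $\mu_{x,2^{-j}}$ satisfies $\alpha(\lambda_{0,R})=0$ for all $R$. So $\lambda$ is flat, on some $V$, and $N_j(x)$ tends along the subsequence to the projection onto $V'$. By the claim $V'$ is independent of the subsequence, and $V'$ and $s$ determine $V$. Every tangent measure at $x$ is a multiple of a dilate of such a $\lambda$.
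\end{proof}

\begin{proof}[Proof of Theorem \ref{mthm}]
We reduce to AD-regular measures by means of suppressed kernels \cite{NTrV} and a covering argument of Pajot, as used in \cite{NTV2}.

We may assume that $\mu$ has compact support. Up to a null set, $\hn$ is a countable union of compact sets $F$ of positive measure with the following property. There are $M<\infty$ and a compact set $F_0\supset F$ of diameter at most $1$ such that:
\begin{itemize}
\item for $x\in F_0$, all truncated integrals of $R_s(x^{-1}\cdot)$ are bounded by $M$, $\mu(B(x,r))\le Mr^s$ for $r>0$, and $\mu(B(x,r))\ge r^s/M$ for $r\le1$;
\item for $x\in F$ and $r\le1$, $\mu(F_0\cap B(x,r))\ge r^s/M$.
\end{itemize}
Here we used the density theorem, which is valid because of \eqref{dens}. Fix such an $F$; constants may now depend on it. Let $h=\dist(\cdot,F)$. Then $\mu(B(x,r))\le\lambda(x,r):=M(r+h(x))^s$ for all $x$ and $r$.

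Let $\eta$ be Lipschitz, equal to $0$ on $[0,1/8]$ and to $1$ on $[1/4,\infty)$. Put
$$k_\e(x,y)=R_s(x^{-1}y)\,\eta\Big(\frac{d(x,y)}{\e+h(x)+h(y)}\Big).$$
This bounded antisymmetric kernel vanishes for $d(x,y)\le(\e+h(x))/8$ and equals $R_s(x^{-1}y)$ for $d(x,y)\ge\e+h(x)$. Uniformly in $\e$, it satisfies
$$|k_\e(x,y)|\lesssim\frac1{\lambda(x,d(x,y))},\qquad|k_\e(x,y)-k_\e(\tilde x,y)|\lesssim\frac{d(x,\tilde x)}{d(x,y)\lambda(x,d(x,y))},$$
the latter for $d(x,\tilde x)\le d(x,y)/2$. Moreover $|\int k_\e(x,y)\,d\mu y|\lesssim1$ for all $x$. To see this, compare with the integral truncated at radius $3(\e+h(x))$ around a nearest point of $F$. We now use the $T1$ theorem of Hyt\"onen and Martikainen \cite{HM}. It applies in geometrically doubling spaces to measures dominated by a function $\lambda$ which is increasing and doubling in $r$. For an antisymmetric kernel it bounds the $L^2$ norm in terms of the two kernel estimates above and the $BMO$ norm of $T1$. So the operators with kernels $k_\e$ are uniformly bounded in $L^2(\mu)$.

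Choose balls $B_i=B(x_i,r_i)$, with $x_i\in F_0\setminus F$ and $r_i=h(x_i)/100$, such that the $2B_i$ are disjoint and the $10B_i$ cover $F_0\setminus F$. Then $\mu(B_i)\approx\mu(10B_i)\approx r_i^s$. Fix $V\in Gr(n,s)$ and a compact $S\subset V\cap B(1)$ on which Haar measure is AD-regular, for instance the closure of a Christ cube. Let $\sigma_i$ be the multiple of $\mathcal H^s\lfloor x_i\delta_{r_i}S$ of mass $\mu(B_i)$, and put
$$\tilde\mu=\mu\lfloor F+\sum_i\sigma_i.$$
This measure is AD-regular. For balls centred on $F$, the upper bound follows from that for $\mu$. The lower bound follows from $\tilde\mu(B(x,r))\gtrsim\mu(F_0\cap B(x,r/2))$. For balls centred on $\spt\sigma_i$, use $\sigma_i$ when $r\lesssim r_i$, and a nearest point of $F$ otherwise.

Next, $R_s$ is bounded in $L^2(\tilde\mu)$. Given $f\in L^2(\tilde\mu)$, let $\hat f$ equal $f$ on $F$, the $\sigma_i$-mean of $f$ on $B_i$, and $0$ elsewhere. Then $\|\hat f\|_{L^2(\mu)}\le\|f\|_{L^2(\tilde\mu)}$. The bilinear forms of $k_\e$ at $(f,g)$ for $\tilde\mu$ and at $(\hat f,\hat g)$ for $\mu$ differ by at most a constant times
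$$\iint\frac{(h(x)+h(y))\,|f(x)|\,|g(y)|}{(d(x,y)+h(x)+h(y))^{s+1}}\,d\tilde\mu\,d\tilde\mu\lesssim\int\big(|f|\,\mathsf Mg+|g|\,\mathsf Mf\big)\,d\tilde\mu,$$
where $\mathsf M$ now refers to $\tilde\mu$. So $k_\e$ is uniformly bounded in $L^2(\tilde\mu)$. On the blocks $B_i\times B_i$ it vanishes, while $R_s$ is bounded there since $\sigma_i$ is a piece of a translated flat measure. Off these blocks $d(x,y)\gtrsim h(x)$ on $\spt\tilde\mu$. Hence there $k_\e$ and the $\e$-truncation of $R_s$ differ only where $d(x,y)\approx\e+h(x)$, and the difference is dominated by $\mathsf M$.

Theorem \ref{qthm} and Proposition \ref{unique} now apply to $\tilde\mu$. The measures $\mu$ and $\tilde\mu$ agree on $F$, and almost every point of $F$ is a density point of $F$ for both. At such points they have the same tangent measures.
\end{proof}

\section{Reflectionless measures}\label{srefl}

We begin with a Liouville theorem on $V\in Gr(n,s)$. Write $\psi*\kappa(y)=\int_V\psi(x)\kappa(x^{-1}y)\,dx$. We regard $R_s$ as a principal value distribution on $V$, and define the distribution $\Lambda$ by
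$$\psi*\Lambda(y)=\frac12\int_V\frac{2\psi(y)-\psi(yv)-\psi(yv^{-1})}{\|v\|^{s+1}}\,dv.$$

\begin{lm}\label{liou}
Let either $\kappa=R_s$ and $0\le a<1$, or $\kappa=\Lambda$ and $0\le a<2$. Let $u$ be a distribution on $V$ such that
$$|\langle u,\f\circ\delta_{1/r}\rangle|\le Cr^{s+a}\|\f\|_{C^1}\quad\text{for }r\ge1,\ \f\in C_c^\infty(V\cap B(1)).$$
If $\langle u,\psi*\kappa\rangle=0$ for all $\psi\in C_c^\infty(V)$ with $\int\psi=0$, then $u$ is a polynomial in $v'$ of degree at most $a$.
\end{lm}

\begin{proof}
Since $\int\psi=0$, the function $\psi*\kappa$ and its derivatives decay one order faster than those of $\kappa$. So the pairing converges, by a dyadic decomposition, and it is continuous in the Schwartz topology. The hypothesis therefore holds for Schwartz functions with integral zero. Put $L=V'$, $l=\dim L$, and write $v=(z,t)$.

Suppose first that $V$ is vertical. We show that $u$ is a polynomial in $t$. If $\kappa=R_s$ we use only its last component in this step, so $\kappa$ depends only on $|z|$ and $t$. Choose orthonormal coordinates $L=\R^{l_0}\times\mathbb C^m$ in which $A(z,w)=2\sum_{i=1}^ma_i\operatorname{Im}(z_i\bar w_i)$ with $a_i>0$. For $\lambda\ne0$, $\xi\in\R^{l_0}$ and $p,q\in\mathbb N^m$, let $e^{\lambda,\xi}_{pq}$ be the matrix coefficients of the Schr\"odinger representations of $V$ in the Hermite basis. They are $e^{i\lambda t+i\xi\cdot z_0}$ times rescaled special Hermite functions, see \cite{Th}. With $\mathsf L_k$ the Laguerre polynomials,
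$$e^{\lambda,\xi}_{qq}(z,t)=e^{i\lambda t+i\xi\cdot z_0}\prod_{i=1}^m\mathsf L_{q_i}(2a_i|\lambda||z_i|^2)e^{-a_i|\lambda||z_i|^2}.$$
As $\kappa$ is invariant under the rotations of each $z_i$, it acts diagonally:
$$e_{pq}^{\lambda,\xi}*\kappa=\hat\kappa_q(\lambda,\xi)\,e_{pq}^{\lambda,\xi},\qquad\hat\kappa_q(\lambda,\xi)=\big\langle\kappa,\overline{e^{\lambda,\xi}_{qq}}\big\rangle.$$
The function $\hat\kappa_q$ is smooth on $\{\lambda\ne0\}$. To see this, split off a compactly supported part of $\kappa$ and integrate the rest by parts in $t$.

We check that $\hat\kappa_q$ has no zeros there. For $\Lambda$ it equals $\int(1-\operatorname{Re}e^{\lambda,\xi}_{qq})\|v\|^{-s-1}dv>0$. For $R_s$ and $l=0$ it is the symbol of the Hilbert transform. For $R_s$ and $l>0$, we have $\kappa=c\,\partial_t\|v\|^{-l}$ because $s=l+2$, and
$$\int_\R\|(z,t)\|^{-l}e^{-i\lambda t}\,dt=c\int_{|\lambda|}^\infty(w^2-\lambda^2)^{l/4-1}e^{-w|z|^2}\,dw.$$
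Using $\int_0^\infty e^{-(w+b)x}\mathsf L_k(2bx)\,dx=(w-b)^k(w+b)^{-k-1}$, we obtain
$$\hat\kappa_q(\lambda,\xi)=c\lambda\int_{|\lambda|}^\infty(w^2-\lambda^2)^{l/4-1}w^{-l_0/2}e^{-|\xi|^2/4w}\prod_{i=1}^m\frac{(w-a_i|\lambda|)^{q_i}}{(w+a_i|\lambda|)^{q_i+1}}\,dw$$
with $c\neq0$. Since $|A(z,w)|\le2|z||w|$, we have $a_i\le1$, and the integrand is positive.

For $\chi\in C_c^\infty(\{\lambda\ne0\})$, the function $\psi_\chi=\iint\chi(\lambda,\xi)e^{\lambda,\xi}_{pq}\,d\lambda\,d\xi$ is Schwartz with integral zero, and $\psi_\chi*\kappa=\psi_{\chi\hat\kappa_q}$. Hence $u$ annihilates every $\psi_\chi$. Special Hermite expansions converge in the Schwartz topology. So $u$ annihilates all Schwartz functions whose Fourier transform in $t$ is compactly supported in $\{\lambda\ne0\}$. Consequently $u=\sum_{i\le N}g_i(z)t^i$ with tempered $g_i$, and $g_N\ne0$ unless $u=0$. If $V$ is horizontal, we have this form with $N=0$ from the start.

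Next we show that $g_N$ is a polynomial; we may assume $l>0$. Let $\eta$ be a Schwartz function on $L$ whose Fourier transform has compact support away from $0$. In the vertical case take $\psi=\eta(z)\eta_1(t)$ with $\eta_1\in C_c^\infty$ and $\int\eta_1=1$. All moments of $\psi$ vanish, so $\psi*\kappa$ is Schwartz. Testing with $\partial_t^N\psi$ gives $\langle g_N,\eta*\bar\kappa\rangle=0$, where $\bar\kappa=\int\kappa\,dt$ and we now use the first $2n$ components of $R_s$. In the horizontal case the same holds with $\bar\kappa=\kappa$. The kernel $\bar\kappa$ is a multiple of the Euclidean Riesz kernel of $L$, or of the kernel of $(-\Delta)^{1/2}$. Its symbol is $c\xi/|\xi|$ or $c|\xi|$. So the Fourier transform of $g_N$ is supported at $0$, and $g_N$ is a polynomial, say of degree $D$.

For a suitable $\f=\f_1(z)\partial_t^N\f_2(t)$, the number $|\langle u,\f\circ\delta_{1/r}\rangle|$ grows like $r^{s+2N+D}$. Thus $2N+D\le a<2$, which proves the lemma.
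\end{proof}

Fix $\zeta\in C_c^\infty(1/2,1)$ with $\zeta\ge0$ and $\int\zeta(r)\,dr/r=1$. For an odd kernel $K$ put
$$K_\rho(p)=\zeta(\|p\|/\rho)K(p),\qquad K^T=\int_{1/T}^TK_\rho\frac{d\rho}\rho,\qquad K_\rho\nu(x)=\int K_\rho(x^{-1}y)\,d\nu y,$$
and define $K^T\nu$ likewise. By oddness,
\begin{equation}\label{anti}
\int\psi\,K_\rho\nu\,d\nu=\frac12\iint K_\rho(x^{-1}y)(\psi(x)-\psi(y))\,d\nu x\,d\nu y.
\end{equation}
Let $\psi$ be a test function for $\nu\in\M$. Then this integral is $O(\rho)$. It is also $O(1/\rho)$, since $K_\rho\nu$ has Lipschitz constant $O(1/\rho)$. So we can define
$$\langle K\nu,\psi\rangle=\lim_{T\to\infty}\int\psi\,K^T\nu\,d\nu.$$
If $\nu_i\to\nu$ in $\M$, then $\psi_i=\psi-c_i\phi$ is a test function for $\nu_i$ for suitable $c_i\to0$, and $\langle K\nu_i,\psi_i\rangle\to\langle K\nu,\psi\rangle$. We use the notation $\psi_i$ in this sense below.

\begin{df}
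A measure $\nu\in\M$ is \emph{reflectionless} if $\langle R_s\nu,\psi\rangle=0$ for all test functions $\psi$.
\end{df}

This property is preserved by weak limits and by $\nu\mapsto\nu_{y,\rho}$, $y\in\spt\nu$. In the rest of this section $K=R_s$.

\begin{lm}\label{half}
Let $\nu\in\M$ be reflectionless.
\begin{enumerate}
\item[(a)] Let $\ell(y)=e\cdot y'$ or $\ell(y)=\pm t_y$. If $\ell\ge0$ on $\spt\nu$, then every limit of $\nu_{0,r}$ as $r\to0$ is supported in $\{\ell=0\}$.
\item[(b)] If $\spt\nu$ is a homogeneous subgroup $V$, then $\nu$ is flat.
\end{enumerate}
\end{lm}

\begin{proof}
(a) Let $\phi_r$ be the multiple of $\phi\circ\delta_{1/r}$ with $\nu$-integral $1$. Then $\int\phi_rK_\rho\nu\,d\nu$ is $O(\rho/r)$ for $\rho\le r$, and it is $K_\rho\nu(0)+O(r/\rho)$ for $\rho\ge r$. Testing with $\phi_{1/T}-\phi_T$ gives $|K^T\nu(0)|\lesssim1$. The component of $K$ corresponding to $\ell$ is nonnegative on $\spt\nu$, so it is $\nu$-integrable. Its integral over $B(Rr)\setminus B(r/R)$ therefore tends to $0$ with $r$, for each $R$. This is (a).

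(b) By AD-regularity, $V\in Gr(n,s)$ and $\nu=\theta\,dv$ with $\theta\approx1$. As $K$ is bounded in $L^2(V)$, the functions $K^T\nu$ converge modulo constants, weakly in $L^2_{\rm loc}$ along a subsequence, to some $b$. We have $\int\psi\theta b\,dv=0$ for all Lipschitz $\psi$ of compact support with $\int\psi\theta\,dv=0$, so $b$ is constant. Hence $\langle\theta,\psi*R_s\rangle=\int\psi b\,dv=0$ whenever $\int\psi\,dv=0$. By Lemma \ref{liou}, $\theta$ is constant.
\end{proof}

\begin{pr}\label{touch}
Let $\nu\in\M$ be reflectionless and not flat, with $\spt\nu\subset V_L$. Then there is a subspace $L_1\subset L$ with $\dim L_1=\dim L-1$ such that some limit of measures $\nu_{y,\rho}$, $y\in\spt\nu$, is supported in $V_{L_1}$.
\end{pr}

\begin{proof}
Let $E=\spt\nu$. Suppose first that some $c\in V_L$ has a nearest point $b\in E$ for which $w=c^{-1}b$ has $w'\ne0$. For $y\in b^{-1}E$ with $\|y\|\le1$,
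$$0\le\|wy\|^4-\|w\|^4=\ell(y')+O(\|y\|^2),\qquad\ell(z)=4|w'|^2w'\cdot z+2t_wA(w',z).$$
Thus the limits of $\nu_{b,r}$ as $r\to0$ are supported in $V_L\cap\{\ell\ge0\}$. Since $w'\in L$ and $\ell(w')>0$, Lemma \ref{half}(a) gives the assertion with $L_1=L\cap\ker\ell$.

Otherwise every $c\in V_L$ has a nearest point $b$ with $b^{-1}c=(0,\tau)$. We show that $\nu$ is then flat. Let $G=\dist(\cdot,E)^4$. For $z\in L$,
$$G(c\cdot(\e z,0))\le\|(\e z,\tau)\|^4=G(c)+\e^4|z|^4.$$
Apply this $N$ times with $\e=1/N$ and let $N\to\infty$. We get $G(c\cdot(z,0))\le G(c)$, and so $E\cdot(L\times\{0\})\subset E$. If $A|_L\ne0$, it follows that $E=V_L$, and Lemma \ref{half}(b) applies.

If $A|_L=0$, then $E=L\times S$ for a closed set $S\subset\R$. The case $S=\R$ is again covered by Lemma \ref{half}(b). If $S\ne\R$, blow up at an endpoint of a complementary interval and apply Lemma \ref{half}(a) with $\ell=\pm t$. This produces a measure in $\M$ with support $L\times\{0\}$, so $s=\dim L$. By AD-regularity at large scales, $S$ is finite.

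If $S$ had more than one point, the integral $\int t_{x^{-1}y}\,d(x,y)^{-s-2}d\nu y$ would converge absolutely on $E$. It would be negative on the top sheet and positive on the bottom sheet. Testing with a difference of two bumps on these sheets contradicts the reflectionless property. So $E=L\times\{0\}$, and $\nu$ is flat.
\end{proof}

\section{Flatness and $s$-Riesz transforms}\label{sflat}

In this section we prove Theorem \ref{qthm}, for $\mu\in\M$. Under assumption (i), the word Carleson will mean Carleson with a bound that is uniform over all $\mu\in\M$ with a given operator norm.

For $\nu\in\M$ and $R\ge1$, let $\omega_R(\nu)$ be the supremum of $|\langle R_s\nu,\psi\rangle|$ over test functions supported in $B(R)$ with $\E_\nu(\psi)\le1$. It is bounded on $\M$, by \eqref{anti} and the Cauchy-Schwarz inequality.

\begin{lm}\label{omega}
If (i) holds, then $\omega_R$ is Carleson for every $R$.
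\end{lm}

\begin{proof}
For $q\in\D_j$, rescale a nearly extremal test function. This gives a test function $\psi_q$ for $\mu$, supported in $B(q,(R+1)2^{-j})$, with $\E_\mu(\psi_q)\le2^j$ and
$$\int_{B(q,2^{-j})}\int_{2^{-j-1}}^{2^{-j}}\omega_R(x,r)^2\frac{dr}r\,d\mu x\lesssim|\langle R_s\mu,\psi_q\rangle|^2.$$
Consider those $q$ which are relevant to a ball $B(a,r_0)$. Let $b$ be a weak $L^2(\mu)$ limit of $R_s^T(\mu\lfloor B(a,10Rr_0))$. Then $\|b\|_2^2\lesssim r_0^s$, and
$$\langle R_s\mu,\psi_q\rangle=\int b\,\psi_q\,d\mu+O(2^{-js/2}2^{-j}/r_0).$$
The squares of the errors sum to $O(r_0^s)$, and Lemma \ref{bessel} bounds the main terms.
\end{proof}

For $0\le k\le2n$, define the \emph{excess} by
$$e_k(\nu)^2=\min_P\int\frac{d_E(y',P)^2}{(1+\|y\|)^{s+3}}\,d\nu y,$$
where $P$ runs over the affine $k$-planes of $\R^{2n}$. It is continuous on $\M$. It vanishes exactly when $\spt\nu\subset V_L$ for some $L$ of dimension $k$. Note that it ignores the coordinate $t$, and that
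\begin{equation}\label{escale}
e_k(\nu_{0,1/2})^2=\frac12\min_P\int\frac{d_E(y',P)^2}{(1/2+\|y\|)^{s+3}}\,d\nu y.
\end{equation}

\begin{lm}\label{decay}
There are $M$ and a neighbourhood of $\{\sigma\in\F:e_k(\sigma)=0\}$ in $\M$ on which
$$e_k(\nu_{0,1/2})^2\le\tfrac34e_k(\nu)^2+M\omega_M(\nu)^2.$$
\end{lm}

\begin{proof}
Otherwise there are $\nu_i\to\sigma\in\F$, with $\e_i=e_k(\nu_i)\to0$, which violate the inequality for $M=i$. By \eqref{escale}, $\e_i>0$ and $\omega_R(\nu_i)=o(\e_i)$ for every $R$. Let $V=\spt\sigma$. Let $H_i:\R^{2n}\to\R^{2n-k}$ be orthonormal affine coordinates normal to a minimizing plane, and put $f_i(y)=H_i(y')/\e_i$. Then
\begin{equation}\label{fnorm}
\int|f_i|^2(1+\|y\|)^{-s-3}\,d\nu_i=1.
\end{equation}

Let $f$ be a component of $f_i$. Then $\e_i(f(y)-f(x))\,d(x,y)^{-s-1}$ is the component of $R_s(x^{-1}y)$ in a unit direction. Let
$$J_T(x,y)=d(x,y)^{-s-1}\int_0^T\zeta(d(x,y)/\rho)\frac{d\rho}\rho,\qquad J^T=d^{-s-1}-J_T.$$
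Let $\psi$ be a test function for $\nu_i$ supported in $B(R)$, and let $T\ge8R$. The scales $\rho>T$ contribute to $\e_i^{-1}\langle R_s\nu_i,\psi\rangle$, in this direction,
$$\int\psi(x)\int\Big(f(y)\big(J^T(x,y)-J^T(0,y)\big)-f(x)J^T(x,y)\Big)\,d\nu_iy\,d\nu_ix.$$
This is $O(T^{-1/2}\|\psi\|_2)$ by \eqref{fnorm} and the Cauchy-Schwarz inequality. So \eqref{anti} gives
\begin{equation}\label{weak}
\Big|\iint(f(x)-f(y))(\psi(x)-\psi(y))J_T\,d\nu_i\,d\nu_i\Big|\lesssim o(1)\,\E_{\nu_i}(\psi)^{1/2}+T^{-1/2}\|\psi\|_{L^2(\nu_i)}.
\end{equation}

Take $T=8R$, $\chi=\phi\circ\delta_{1/R}$ and $\psi=\chi^2g$, where $g=f-c$ and the bounded constant $c$ makes $\psi$ a test function. We have
$$(g(x)-g(y))(\psi(x)-\psi(y))=\big((\chi g)(x)-(\chi g)(y)\big)^2-g(x)g(y)(\chi(x)-\chi(y))^2.$$
The integral of the last term against $J_T$ is $O(1)$ by \eqref{fnorm}. Also $\E_{\nu_i}(\psi)\lesssim\E_{\nu_i}(\chi g)+1$. Hence the finite number $\E_{\nu_i}(\chi g)$ is at most $C+C\E_{\nu_i}(\chi g)^{1/2}$, and so is bounded. As $R$ was arbitrary,
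\begin{equation}\label{energy}
\limsup_{i\to\infty}\int_{B(R)}\int_{B(R)}\frac{|f_i(x)-f_i(y)|^2}{d(x,y)^{s+1}}\,d\nu_i\,d\nu_i\lesssim1\quad\text{for every }R.
\end{equation}

Pass to a subsequence with $f_i\nu_i\to f_\infty\sigma$ weakly. Then $\int|f_\infty|^2(1+\|y\|)^{-s-3}d\sigma\le1$. Let $\psi$ be a smooth test function for $\sigma$, and use $\psi_i$ in \eqref{weak}. By \eqref{energy}, the region $d(x,y)<\rho$ contributes $O(\rho^{1/2})$. Away from the diagonal we can pass to the limit. Letting $\rho\to0$ and $T\to\infty$, we get $\int f_\infty\,(\psi*\Lambda)\,d\sigma=0$. By Lemma \ref{liou} with $a=3/2$, we have $f_\infty(v)=H(v')$ on $V$ for an affine map $H$ on $\R^{2n}$.

Let $f_i^\rho(x)$ be the $\nu_i$-average of $f_i$ with weight $\phi(\delta_{1/\rho}(x^{-1}\cdot))$. By \eqref{energy}, $\limsup_i\int_{B(R)}|f_i-f_i^\rho|^2d\nu_i\lesssim\rho$. By weak convergence, $|f_i^\rho(x)-H(x')|\le C\rho+o(1)$ uniformly on $\spt\nu_i\cap B(R)$. Hence $\int_{B(R)}|f_i-H|^2d\nu_i\to0$ for every $R$. Outside $B(R)$ we use \eqref{fnorm}, and we let $R\to\infty$. This gives
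$$\limsup_{i\to\infty}\int|f_i-H|^2(1/2+\|y\|)^{-s-3}\,d\nu_i\le1.$$
Using the plane $\{H_i=\e_iH\}$ in \eqref{escale}, we find $e_k((\nu_i)_{0,1/2})^2\le(1/2+o(1))\e_i^2$. This is a contradiction.
\end{proof}

The lemma does not say that flatness is inherited by smaller scales, since it gives no control of $t$. We use it only to count the crossings of a level by the excess.

\begin{pr}\label{pack}
If (i) holds, every compact subset of $\M\setminus\F$ is Carleson.
\end{pr}

\begin{proof}
Let $\Z$ be the closed set of those $\nu\in\M$ which have no Carleson neighbourhood. Compact sets disjoint from $\Z$ are Carleson, so we must show that $\Z\subset\F$.

If $\nu$ is not reflectionless, then some $\omega_R$ is bounded below near $\nu$. By Lemma \ref{omega}, the elements of $\Z$ are therefore reflectionless.

Next, if $\nu\in\Z$ and $y\in\spt\nu$, then $\nu_{y,\rho}\in\Z$. Indeed, suppose that $\nu_{y,\rho}$ has a Carleson neighbourhood $\U$. For all $\lambda$ near $\nu$ and all $w\in\spt\lambda$ in a fixed small ball around $y$, we have $\lambda_{w,\rho}\in\U$. So $\nu$ has a neighbourhood $\U'$ with
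$$1_{\U'}(x,r)\le Cr^{-s}\int_{B(x,Cr)}1_{\U}(w,\rho r)\,d\mu w,$$
and $\U'$ is Carleson by Fubini's theorem.

Suppose that $\Z\not\subset\F$. Choose a non-flat $\nu\in\Z$ with $\spt\nu\subset V_L$ and with $k=\dim L$ as small as possible. By Proposition \ref{touch}, $k\ge1$. Put $e=e_{k-1}$. By minimality, the elements of $\Z$ with $e=0$ are flat. By compactness and Lemma \ref{decay}, there is $c_0>0$ such that
\begin{equation}\label{zdecay}
e(\lambda_{0,1/2})\le\tfrac{\sqrt3}2e(\lambda)\quad\text{for }\lambda\in\Z\text{ with }e(\lambda)\le c_0.
\end{equation}
For $0<c<c_0$ let
$$\mathcal X_c=\{\lambda\in\M:e(\lambda)\le c\le e(\lambda_{0,1/2})\},\qquad\mathcal Y_c=\{\lambda\in\M:e(\lambda)>c>e(\lambda_{0,1/2})\}.$$
The compact set $\mathcal X_c$ misses $\Z$ by \eqref{zdecay}, so it is Carleson. Between two visits to $\mathcal Y_c$, a sequence $(\mu_{x,2^{-j}r})_{j\ge0}$ must visit $\mathcal X_c$. So the open set $\mathcal Y_c$ is Carleson too, and it misses $\Z$. But by \eqref{zdecay}, any $\lambda\in\Z$ with $0<e(\lambda)<c_0$ lies in some $\mathcal Y_c$. Hence no such $\lambda$ exists.

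On the other hand, Proposition \ref{touch} gives $y$ and $\rho$ with $e(\nu_{y,\rho})<c_0$. Since $\nu_{y,\rho}\in\Z$ is not flat, $e(\nu_{y,\rho})>0$. This is a contradiction.
\end{proof}

The flat measures with $\dim V'=s$ and those with $\dim V'=s-2$ form two disjoint compact subsets of $\F$, one of which may be empty. Choose disjoint open neighbourhoods $\U_s$ and $\U_{s-2}$ of them, on which Lemma \ref{decay} holds with $k=s$ and $k=s-2$ respectively. Put $\beta=e_k$ on $\U_k$, and $\beta=1$ elsewhere.

\begin{cor}\label{beta}
If (i) holds, then $\beta$ is Carleson.
\end{cor}

\begin{proof}
Let $\mathcal N$ be the set of $\nu$ for which $\nu$ and $\nu_{0,1/2}$ do not lie in a common $\U_k$. It is compact and disjoint from $\F$. We have
$$\beta(\nu_{0,1/2})^2\le\tfrac34\beta(\nu)^2+M\omega_M(\nu)^2+C1_{\mathcal N}(\nu).$$
Sum over dyadic scales, and use Lemma \ref{omega} and Proposition \ref{pack}.
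\end{proof}

It remains to control the density of $\mu$ and, near horizontal subgroups, the coordinate $t$. The next lemma will serve for this and for the converse implication.

\begin{lm}\label{pieces}
Let $K$ be an odd kernel, let $\nu\in\M$, and let $\psi\in C^2$ be a test function supported in $B(R)$. Then
$$\Big|\int\psi\,K_\rho\nu\,d\nu\Big|\lesssim\|\psi\|_{C^2}\min(\rho,1/\rho)^{3/4}\alpha^*(\nu).$$
\end{lm}

\begin{proof}
Assume $\|\psi\|_{C^2}=1$, and let $\sigma$ be an approximant of $\nu$. Let first $\rho\le1$. By \eqref{anti}, twice the integral equals
$$\int_{B(R+1)}\int K_1(v)\big(\psi(x)-\psi(x\,\delta_\rho v)\big)\,d\nu_{x,\rho}v\,d\nu x.$$
The integrand has E-Lipschitz constant $O(\rho)$ in $v$. By \eqref{c2}, we can replace $\nu_{x,\rho}$ by $\sigma$ with an error $O(\rho^{3/4}\alpha^*)$. The inner integral then becomes a function $G(x)$, supported in $B(R+1)$, with E-Lipschitz constant $O(\rho)$. By right invariance $\int G\,d\sigma=0$. So \eqref{c1} gives $|\int G\,d\nu|\lesssim\rho\alpha^*$.

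Let now $\rho\ge1$, and write $K_\rho\nu=K_\rho(\nu-\sigma)+K_\rho\sigma$. By \eqref{c1}, the first term oscillates by $O(\rho^{-3/4}\alpha^*)$ on $B(R)$. This suffices, since $\int\psi\,d\nu=0$. The second term vanishes on $\spt\sigma$ by oddness, and has E-Lipschitz constant $O(1/\rho)$ on $B(R)$. So $\int\psi K_\rho\sigma\,d\nu=\int\psi K_\rho\sigma\,d(\nu-\sigma)=O(\alpha^*/\rho)$.
\end{proof}

\begin{lm}\label{alpha}
For every $\gamma>0$ there are $M$ and an open neighbourhood $\U$ of $\F$ in $\M$ on which
$$\alpha\le\gamma\alpha^*+M(\beta+\omega_M).$$
\end{lm}

\begin{proof}
Otherwise there are $\nu_i\to\sigma\in\F$ with $0<\e_i=\alpha(\nu_i)\to0$, such that
$$\alpha^*(\nu_i)\le\e_i/\gamma,\qquad\beta(\nu_i)+\omega_R(\nu_i)=o(\e_i)\quad\text{for every }R.$$
Constants may now depend on $\gamma$. Let $V=\spt\sigma$, and let $\sigma_i\to\sigma$ be approximants of $\nu_i$. Then \eqref{c1} and \eqref{c2} hold for $\nu_i$ and $\sigma_i$, with $\e_i$ in place of $\alpha^*$. We pass to subsequences freely.

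\emph{Step 1.} There are $V_i\in Gr(n,s)$, $V_i\to V$, such that
\begin{equation}\label{vi}
\int_{B(R)}d_E(y,V_i)\,d\nu_iy=o(\e_i)\quad\text{for every }R.
\end{equation}

We first make an observation about affine functions $H_i$ on $\R^{2n+1}$ with bounded gradients:
\begin{equation}\label{centre}
\text{if }\int_{B(1)}|H_i|\,d\nu_i=o(\e_i),\text{ then }H_i(0)=o(\e_i).
\end{equation}
Indeed, the $\sigma_i$-integral of $\phi\,H_i\circ\delta_\rho$ is $H_i(0)\int\phi\,d\sigma_i$ by symmetry. So for each fixed $\rho\le1$, \eqref{c1} gives $|H_i(0)|\lesssim(\rho+|H_i(0)|)\rho^{-1/4}\e_i+o(\e_i)$. As $\rho$ is arbitrary, \eqref{centre} follows.

Since $\beta(\nu_i)=o(\e_i)$, this gives linear subspaces $L_i\to L=V'$ with $\int_{B(R)}d_E(y',L_i)\,d\nu_i=o(\e_i)$ for every $R$. If $V$ is vertical, take $V_i=V_{L_i}$.

Suppose that $V$ is horizontal, so that $\sigma_i$ is horizontal for large $i$. Let $\tau(x,y)=t_{x^{-1}y}=t_y-t_x-A(x',y')$. Testing \eqref{c1} and \eqref{c2} with $|t|\phi$ gives
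\begin{equation}\label{tau}
\int_{B(R)}|t|\,d\nu_i\lesssim\e_i,\qquad\int_{B(R)}\int_{B(x,\rho)}|\tau(x,y)|\,d\nu_iy\,d\nu_ix\lesssim\rho^{s+7/4}\e_i\quad(\rho\le1/2).
\end{equation}
The bound $\int_{B(1/4)}\int_{B(1/4)}|A(x',y')|\,d\nu_i\,d\nu_i\lesssim\e_i$ follows. Hence the forms $\e_i^{-1}A|_{L_i}$ are bounded, and we may assume that they converge to an antisymmetric form $a$ on $L$. We may also assume that $\e_i^{-1}t\,\nu_i$ converges weakly to a signed measure $g$ on $L$. By \eqref{tau}, the measure
$$\sigma\times g-g\times\sigma-a\,\sigma\times\sigma$$
has total variation $O(\rho^{s+7/4})$ on $\{|x|<R,\ |x-y|<\rho\}$.

Convolve it along the diagonal with an even mollifier. The result has the smooth density $G(y)-G(x)-a(x,y-x)$, where $G$ is the mollification of $g$. This density has average size $O(\rho^{7/4})$ where $|x-y|<\rho$, so $dG(x)=a(x,\cdot)$. The Hessian of $G$ is symmetric, and therefore $a=0$ and $G$ is constant. Thus $g=c\sigma$.

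Now average the identity $t_x=t_y-\tau(x,y)-A(x',y')$ over $y$, with weight $\phi(\delta_{1/\rho}(x^{-1}y))\,d\nu_iy$. Using \eqref{tau} and $a=0$, we get $\limsup_i\int_{B(R)}|t/\e_i-c|\,d\nu_i\lesssim\rho^{7/4}$ for every small $\rho$. So this limit is $0$, and $c=0$ by \eqref{centre}.

Finally, $A|_{L_i}=o(\e_i)$ implies that $L_i$ is within $o(\e_i)$ of a subspace on which $A$ vanishes. This is because $A$ is nondegenerate, so that the equations $A(v_j,v_l)=0$, $j<l$, have independent differentials at any linearly independent $v_1,\dots,v_s$. These subspaces give \eqref{vi}.

\emph{Step 2.} Let $\tilde\sigma_i$ be the flat measure on $V_i$ with $\int\phi\,d\tilde\sigma_i=\int\phi\,d\nu_i$. Testing $\nu_i-\sigma_i$ with $\phi$ and with $\phi\,d_E(\cdot,V_i)$ shows that $[\sigma_i-\tilde\sigma_i]\lesssim\e_i$. So \eqref{c1} and \eqref{c2} remain true for $\tilde\sigma_i$. Put $u_i=(\nu_i-\tilde\sigma_i)/\e_i$. Then $[u_i]\ge1$. By \eqref{vi},
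\begin{equation}\label{vanish}
\int\f_i\,du_i\to0
\end{equation}
whenever the $\f_i$ vanish on $V_i$, are supported in a fixed ball, and are uniformly E-Lipschitz.

By \eqref{c1} we may assume that $u_i\to u$ on $C^1_c$, uniformly on compact families. Suppose that $\f\in C_c^1$ vanishes on $V$. Let $\pi_i$ be the Euclidean projection onto $V_i$, and let $\chi$ be a cutoff equal to $1$ near $\spt\f$. Then $\chi\,\f\circ\pi_i\to0$ in $C^1$, and \eqref{vanish} applies to $\f-\chi\,\f\circ\pi_i$. So $\langle u,\f\rangle=0$. Thus $u$ is a distribution on $V$. By \eqref{c1} it satisfies the growth condition of Lemma \ref{liou} with $a=1/4$.

Let $\psi$ be a smooth test function for $\sigma$. Then $\langle R_s\nu_i,\psi_i\rangle=o(\e_i)$. By Lemma \ref{pieces},
$$\int\psi_i\,R_s^T\nu_i\,d\nu_i=o(\e_i)+O(T^{-3/4}\e_i).$$
Write $R_s^T\nu_i=R_s^T\tilde\sigma_i+\e_iR_s^Tu_i$. The first term vanishes on $V_i$, so by \eqref{vanish} it contributes $o(\e_i)$. Also $R_s^Tu_i\to R_s^Tu$ locally uniformly. Hence $\langle u,\psi*R_s^T\rangle=O(T^{-3/4})$, and letting $T\to\infty$ we get $\langle u,\psi*R_s\rangle=0$. By Lemma \ref{liou}, $u$ is constant. Since $\langle u,\phi\rangle=0$, we conclude that $u=0$.

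\emph{Step 3.} Choose $\f_i$ supported in $B(1)$, with E-Lipschitz constant at most $1$, such that $\int\f_i\,du_i\ge1/2$. For $\rho\le1$ put
$$\f_i^\rho(x)=\frac{\int\f_i(x\,\delta_\rho v)\phi(v)\,d\tilde\sigma_iv}{\int\phi\,d\tilde\sigma_i}.$$
By right invariance, $\int(\f_i-\f_i^\rho)\,d\tilde\sigma_i=0$. Moreover $\int(\f_i-\f_i^\rho)\,d\nu_i$ is a bounded multiple of
$$\int_{B(2)}\int\big(\f_i(x)-\f_i(x\,\delta_\rho v)\big)\phi(v)\,d\tilde\sigma_iv\,d\nu_ix.$$
By \eqref{c2}, replacing $\tilde\sigma_i$ by $(\nu_i)_{x,\rho}$ costs $O(\rho^{3/4}\e_i)$. After this replacement the integral is zero by antisymmetry. Thus $|\int(\f_i-\f_i^\rho)\,du_i|\lesssim\rho^{3/4}$.

For fixed $\rho$, the function $\f_i^\rho$ agrees on $V_i$ with a bounded multiple of $\int\f_i(y)\phi(\delta_{1/\rho}(x^{-1}y))\,d\tilde\sigma_iy$. The latter functions are bounded in $C^2$, and so precompact in $C^1$. By \eqref{vanish} and $u=0$, we get $\int\f_i^\rho\,du_i\to0$. Hence $1/2\lesssim\rho^{3/4}$, which is false for small $\rho$.
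\end{proof}

\begin{proof}[Proof of Theorem \ref{qthm}]
Clearly (iii) implies (i).

Assume (i). By Lemmas \ref{alpha} and \ref{omega}, Proposition \ref{pack} and Corollary \ref{beta}, we have $\alpha\le\gamma\alpha^*+h_\gamma$ on $\M$. Here $h_\gamma=M(\beta+\omega_M)+C1_{\M\setminus\U}$ is Carleson. Let $g(x,r)=\alpha_\mu(x,r)1_{[r_1,r_2]}(r)$, so that $\|g\|_{\mathcal C}<\infty$. Since $\alpha$ is bounded,
$$\alpha^*(x,r)\le g^*(x,r)+C(r_1/r)^{1/4}+C(r/r_2)^{1/4}\quad\text{for }r_1\le r\le r_2.$$
So \eqref{star} gives $\|g\|_{\mathcal C}\le C\gamma(\|g\|_{\mathcal C}+1)+\|h_\gamma\|_{\mathcal C}$, with $C$ independent of $\gamma$, $r_1$ and $r_2$. Take $\gamma=1/(2C)$, and let $r_1\to0$ and $r_2\to\infty$. This gives (ii).

Assume (ii), and let $K$ be an odd kernel. Let $S_j$ be Coifman's approximation to the identity on $(\spt\mu,d,\mu)$, built from the functions $\phi(\delta_{2^j}(x^{-1}y))$, and let $D_j=S_j-S_{j-1}$. For bounded $b$ one has the standard estimate
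$$\|b\|_{BMO(\mu)}^2\lesssim\sup_{a,r_0}r_0^{-s}\sum_{2^{-j}\le r_0}\int_{B(a,r_0)}|D_jb|^2\,d\mu,$$
see \cite{DJS} and \cite{DH}. The kernel $D_j(x,\cdot)$ has $\mu$-integral zero. It is the restriction to $\spt\mu$ of a smooth function supported in $B(x,C2^{-j})$ with scale invariant bounds. So for $b=K^T\mu$, Lemma \ref{pieces} applied to $\mu_{x,2^{-j}}$ gives $|D_jb(x)|\lesssim\alpha^*(x,2^{-j})$. The right side is comparable to $\alpha^*(x,r)$ for $r\approx2^{-j}$. By \eqref{star}, $K^T\mu$ is bounded in $BMO(\mu)$ uniformly in $T$.

The kernels $K^T$ are antisymmetric, so the $T1$ theorem shows that they are uniformly bounded in $L^2(\mu)$. Smooth and sharp truncations differ by an operator dominated by the Hardy-Littlewood maximal function. Hence (iii) holds.
\end{proof}

\section{Riesz transforms and Cantor sets in $\hn$}

We now show that the first inequality in \eqref{dens} is needed. The construction uses the non-horizontal lines through $0$. They are subgroups, so odd kernels cancel on them. They are also $1$-dimensional at large scales and $2$-dimensional at small scales. The idea of iterating a configuration on which the kernel cancels appears in \cite{JN2}.

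\begin{thm}\label{example}
For every $n\ge1$ and $s\in(1,2)$, there is a compactly supported probability measure $\mu$ in $\hn$ which satisfies \eqref{maxbound} almost everywhere and
$$0<\limsup_{r\to0}\frac{\mu(B(p,r))}{r^s}<\infty\quad\text{for all }p\in\spt\mu.$$
\end{thm}

\begin{proof}
We work in the abelian subgroup $\{(x,0,\dots,0,t)\}$, written additively. Fix an integer $q$ with $q(1-s/2)\ge s$. For $k\ge k_0$ let
$$n_k=2^{qk},\qquad N_k=2^kn_k,\qquad m_k=\prod_{l=k_0}^k(2N_l+1)^{-1}.$$
Define $a_k$ by $(n_ka_k)^s=n_km_k$. Let $v_k=(a_k,0,\dots,0,n_ka_k^2)$ and $d_k=\|N_kv_k\|$. Then $\|iv_k\|\approx a_k\max(|i|,\sqrt{|i|n_k})$ for integers $i$. Consequently
\begin{equation}\label{ends}
m_k\|v_k\|^{-s}\approx n_k^{s/2-1}\le2^{-ks},\qquad m_kd_{k+1}^{-s}\approx2^{-k(s-1)}.
\end{equation}
So $d_{k+1}\le\|v_k\|/100$ if $k_0$ is large. Let $\mu$ be the distribution of $\sum_{k\ge k_0}i_kv_k$, where the digits $i_k$ are independent and uniform in $\{-N_k,\dots,N_k\}$.

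If the digits of $x$ and $y$ first differ at the place $k$, by $i$, then $y-x=iv_k+w$ with $\|w\|\le\|v_k\|/40$. Hence $\|v_k\|/2\le d(x,y)\le3d_k$, and these ranges are disjoint for different $k$. Let $\|v_k\|/2\le r<\|v_{k-1}\|/2$ and $u=r/(n_ka_k)$. Counting digits gives
$$\mu(B(x,r))\lesssim m_kn_k\min(u,u^2)\le r^s.$$
Also $\mu(B(x,Cn_ka_k))\ge m_kn_k=(n_ka_k)^s$. This proves the density statement.

Fix $x$, and let $I_k$ be the integral of $R_s(x^{-1}y)$ over those $y$ whose digits first differ from those of $x$ at the place $k$. The integral of the absolute value over this set is at most a constant times
$$m_k\sum_{i\ge1}\|iv_k\|^{-s}\lesssim m_ka_k^{-s}n_k^{1-s}=1.$$
A truncation cuts at most one of these sets. It is therefore enough to show that $\sum|I_k|<\infty$ for $\mu$ a.e.\ $x$.

Since $\|iv_k\|\ge|i|^{1/2}\|v_k\|$ and $s>1$, the smoothness of $R_s$ gives
$$I_k=m_k\sum_{i\ne0,\ |i+i_k|\le N_k}R_s(iv_k)+O(m_k\|v_k\|^{-s}).$$
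The errors are summable by \eqref{ends}. By the Borel-Cantelli lemma, for almost every $x$ we have $N_k-|i_k|\ge N_k/k^2$ for all large $k$. The terms with $|i|\le N_k/k^2$ then cancel in pairs. The remaining terms contribute at most a constant times
$$m_ka_k^{-s}(N_k/k^2)^{1-s}=(2^k/k^2)^{1-s},$$
which is summable.
\end{proof}

\end{document}
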